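\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.3in]{geometry}
\setlist[enumerate]{label=\normalfont{(\roman*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Theorem~\ref{main}}
\newtheorem*{maincor}{Corollary~\ref{calculus}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ch}{\widehat{\mathbb{C}}}
\DeclareMathOperator{\Int}{int}

\title{Covering moves for closed 4--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study closed, oriented, smooth 4--manifolds via their simple branched coverings of $S^4$. Such a covering is recorded by its branch surface, which may have nodes and cusps, with meridians labelled by transpositions. We show that two labelled surfaces describe diffeomorphic 4--manifolds exactly when they are related by isotopy, stabilization, and three explicit local moves. This solves the covering moves problem for coverings of $S^4$. Complete sets of moves were previously known for coverings of $S^3$ and for coverings of $B^4$ by 2--handlebodies.

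The proof regards a covering as a family of meromorphic functions on the fibers of a Morse 2--function, and reads the moves off a generic 1--parameter family.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Branched coverings allow one to draw a manifold as a knotted submanifold of a sphere. Every closed oriented 3--manifold is a simple covering of $S^3$ branched over a link \cite{Hi,Mo74}. Every closed oriented smooth 4--manifold is a simple covering of $S^4$, of degree four over a surface with transverse double points \cite{P95}, or of degree five over an embedded surface \cite{IP}. (See \cite{BPZ,PZ} for other base manifolds.) In each case the covering is determined by its branch set, labelled by transpositions.

To turn this description into a calculus, one must know when two labelled branch sets give the same manifold. The \emph{covering moves problem}, which goes back to Montesinos \cite{Mo85}, asks for finitely many local moves that answer this question. In dimension three it was solved in stages by Piergallini \cite{P91,P95}, Apostolakis \cite{Ap} and Bobtcheva--Piergallini \cite{BP}. The strongest 4--dimensional result that we know is also in \cite{BP}. It gives moves relating two coverings of $B^4$, branched over ribbon surfaces, whenever the resulting 2--handlebodies agree up to handle slides and cancelling 1--/2--handle pairs. (See \cite{APZ} for a version with Lefschetz fibrations.) One can compare closed manifolds in this way by passing to their 2--skeleta. However, those moves alter the boundary link and ignore the part of the branch surface that closes it up, so they do not relate two given coverings of $S^4$. To our knowledge, no complete set of moves for coverings of $S^4$ was known.

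In this paper we give such a set. As in \cite{Mo85}, branch surfaces may have nodes and cusps. Move I creates a pair of nodes, move II creates a pair of cusps of opposite signs, and move III trades one cusp for two cusps of the other sign. They are given by formulas in Definition~\ref{moves}. All manifolds are smooth, and all diffeomorphisms between oriented manifolds preserve orientation. Our main theorem is as follows.

\begin{maintheorem}
Let $p_0:M_0\to S^4$ and $p_1:M_1\to S^4$ be simple branched coverings by closed, connected, oriented 4--manifolds, whose branch surfaces have at most nodes and cusps. Then $M_0$ and $M_1$ are diffeomorphic if and only if the labelled branch surfaces are related by a finite sequence of isotopies, stabilizations, moves I, II, III, and their inverses.
\end{maintheorem}

The theorem applies in particular to embedded branch surfaces, although the intermediate surfaces may then be singular. We do not bound the intermediate degrees. Together with the existence theorems above, we obtain the following.

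\begin{maincor}
Closed, connected, oriented 4--manifolds up to diffeomorphism correspond bijectively to labelled surfaces in $S^4$ up to isotopy, stabilization, and moves I, II, III.
\end{maincor}

Our strategy resembles the one by which Hughes, Kim and Miller \cite{HKM} obtain a complete set of moves for immersed surfaces. They fix an auxiliary Morse function and carry double points along instead of removing them. They then use dimension counts to list the local models in a generic 1--parameter family, which they call \emph{1--standard}, and each exceptional model is a move. We borrow this term; our auxiliary map is a projection $S^4\to D^2$. Allowing double points is essential for us, since it lets distinct sheets of a covering be modified independently.

The new difficulty is that no 1--parameter family is given in advance. We construct one in two steps. A covering followed by the projection is an indefinite Morse 2--function, and any two of these are joined by a theorem of Gay and Kirby \cite{GK}. We then build the two remaining coordinates by Runge approximation on the fibers and a partition of unity on the base. Cutting off a pole by a partition of unity turns out to be a stabilization. Viewing a 4--dimensional covering as a family of coverings of surfaces is an established idea (see, e.g.\ \cite{APZ,Au,LP}), and the passage from folds of a branch surface to folds of its cover is familiar from bridge trisections \cite{MZ}.

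\subsection*{Organization}
\begin{itemize}
\item[$\circ$] In \textbf{Section~\ref{sec:moves}} we define the moves, check that they preserve the covering manifold, and show that a 1--standard family yields a sequence of moves.
\item[$\circ$] In \textbf{Section~\ref{sec:family}} we construct a 1--standard family between any two coverings by the same manifold. We work near the critical set of a Morse 2--function in \textbf{Section~\ref{sec:critical}} and away from it in \textbf{Section~\ref{sec:poles}}, and prove Theorem~\ref{main} in \textbf{Section~\ref{sec:conclusion}}.
\item[$\circ$] In \textbf{Section~\ref{sec:applications}} we give some sample applications.
\end{itemize}

\section{Labelled surfaces and covering moves}\label{sec:moves}

\subsection{Labelled surfaces}

\begin{definition}\label{covering}
Let $M$ be a closed, connected, oriented 4--manifold. A \emph{covering} is a smooth map $p:M\to S^4$ that preserves orientation at its regular points and has, in suitable local coordinates, one of the forms
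\[
(z,u)\mapsto(z,u),\qquad (z,u)\mapsto(z^2,u),\qquad (z,u)\mapsto\big(\tfrac12(z^3-3uz),u\big),
\]
where $z,u\in\C$. Its critical points are called \emph{ramification points}, and their image $F$ is the \emph{branch surface}. In the third model $F=\{w^2=u^3\}$, and we call the origin a \emph{cusp}. A cusp is positive or negative according to whether the coordinates $(w,u)$ agree with the orientation of $S^4$. We require each point of $F$ to have one ramification point above it, except at \emph{nodes}, where two smooth pieces of $F$ cross transversely.
\end{definition}

The monodromy of a covering of degree $d$ assigns a transposition in $S_d$ to each meridian of $F$. The two transpositions at a node are disjoint. We call $F$ with its monodromy (up to renumbering the sheets) a \emph{labelled surface}; it determines $p$ up to diffeomorphism of $M$. A \emph{stabilization} adds to $F$ a split unknotted 2--sphere labelled $(k\ \,d{+}1)$ for some $k\le d$. It replaces $M$ by $M\#S^4$.

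\subsection{Necks}

One local model will appear several times. Write $r_+=\max(r,0)$.

\begin{definition}\label{neck}
Let $B$ be a manifold, $r:B\to\R$ a smooth function with $0$ as a regular value, and $e:B\to\C\setminus\{0\}$ continuous. We call $\{r=0\}$ the \emph{wall}. A \emph{neck} is the following family of complex curves over $B$, in coordinates $(z,v)$. Where $r\ge0$ the fiber is $\{zv=re\}$. Over the wall this is a $z$--disk and a $v$--disk meeting at a \emph{pinch point}. Where $r<0$ the fiber is the same pair of disks, pulled apart. On a neck we consider functions
\[
\varphi=g(b,z)+v,
\]
with $g$ holomorphic in $z$, and we write $a(b)=\partial_zg(b,0)$.
\end{definition}

\begin{lemma}\label{necklemma}
Suppose that $g$ and $e$ are smooth and that $a\ne0$ at a point of the wall. Near the corresponding pinch point, $(b,\varphi)$ is a double covering of $B\times\C$ branched along a smooth submanifold. This submanifold is parametrized by a point of the wall and $\mu\in\R$, via
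\[
r=\mu^2,\qquad w=g(b,0)+2\mu\sqrt{ae}+O(\mu^2).
\]
\end{lemma}

\begin{proof}
For $r\le0$ each disk is mapped injectively. For $r>0$ we have $\varphi=g+re/z$, whose critical points solve $z^2\partial_zg=re$. Put $r=\mu^2$ and take square roots. The implicit function theorem gives a smooth solution $z=\mu\sqrt{e/a}+O(\mu^2)$, and the critical value is $g+z\,\partial_zg$.
\end{proof}

\subsection{The moves}

\begin{definition}\label{moves}
Each of the following is a family of labelled surfaces $F_t\subset\R^2\times\C$, with $w$ the coordinate on $\C$. In the first two, $\delta=x^2-t+iy$.
\begin{enumerate}[I.]
\item $F_t=\{w^2=\delta^2\}$, with the pieces $w=\delta$ and $w=-\delta$ labelled by disjoint transpositions.
\item $F_t=\{w^2=\delta^3\}$, the branch set of $(x,y,z)\mapsto(x,y,\frac12(z^3-3\delta z))$.
\item $F_t$ is the branch set over the $(x,r)$--plane of the 3--fold covering given by the neck
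\[
w=z^2+(t+ix)z+v,\qquad zv=r_+ .
\]
One piece of $F_t$ is the graph of a function with a crease along $r=0$; we round this crease.
\end{enumerate}
The corresponding \emph{move} replaces $F_{-\varepsilon}$ by $F_\varepsilon$ inside a ball in $S^4$, over which all other sheets are unbranched. We include the mirror images of these moves.
\end{definition}

Move I is the finger move of \cite{HKM}, with labels. To understand move III, put $a=t+ix$. For $r>0$ the ramification points solve $2z^3+az^2=r$, an equation with discriminant $4r(a^3-27r)$. Distinct ramification points have distinct images, since the degree is three. For $r\le0$ there is one ramification point, with image $-a^2/4$. By Lemma~\ref{necklemma}, $F_t$ is smooth at the pinch points with $a\neq0$. Hence for $t\neq0$ the only singularities of $F_t$ lie over the solutions of $a^3=27r>0$. The Jacobian of $a^3-27r$ with respect to $(x,r)$ is $81\operatorname{Re}(a^2)$. So there is one cusp for $t>0$, at $x=0$, and there are two cusps of the opposite sign for $t<0$, at $x=\pm\sqrt3\,t$.

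Each model is weighted homogeneous, and changes only by isotopy away from the origin. The moves can therefore be performed in arbitrarily small balls.

\begin{proposition}\label{sound}
Moves I, II and III preserve the diffeomorphism type of the covering manifold.
\end{proposition}

\begin{proof}
Take the ball to be $[-1,1]^2\times\{|w|\le R\}$ with $R$ large. We claim that its preimage is a union of 4--balls both before and after the move. For moves I and II, each component is a disk bundle over the square. For move III, the coordinate $x$ makes the branched component a bundle over $[-1,1]$. Its fiber consists of two 3--balls joined by a 1--handle, and so is a 3--ball. Thus each move removes 4--balls and glues 4--balls back, which does not change the manifold \cite{Ce}.
\end{proof}

\subsection{1--standard families}

By a \emph{family of coverings} we mean a proper, finite-to-one map $P:E\to S^4\times[0,1]$ with the following property. Each point of $E$ has a neighborhood, a component of the preimage of a small ball, on which $P$ is a homeomorphism or a branched covering of that ball. In the second case we call the branch set a \emph{local branch set}. We do not restrict the way in which different local branch sets meet. We write $t$ for the coordinate on $[0,1]$. In each slice of $E$, some components of degree one may be designated \emph{spare}, and $p_t$ denotes the slice with these deleted.

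\begin{definition}\label{standard}
The family is \emph{1--standard} if every local branch set is, in smooth coordinates preserving $t$, one of the following:
\begin{enumerate}[(a)]
\item a smooth 3--manifold on which $t$ has no critical point (local degree two);
\item a constant family of cusps (local degree three);
\item the model for move II or III, or for its inverse (local degree three);
\item a smooth 3--manifold on which $t$ has a nondegenerate extremum (local degree two), where one of the two sheets lies in a spare component at the times when this local branch set is empty.
\end{enumerate}
We also require that components become or cease to be spare only at points of type (d).
\end{definition}

\begin{proposition}\label{getmoves}
Suppose that $P$ is 1--standard and constant near $t=0$ and $t=1$, and that $p_0$ and $p_1$ are coverings. Then $p_0$ and $p_1$ are related by isotopies, stabilizations, moves I, II, III, and their inverses.
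\end{proposition}

\begin{proof}
A local branch set can be moved by a small $t$--preserving isotopy of its ball, changing $P$ only on the corresponding component of the preimage. This leaves all other sheets fixed, so we may put the local branch sets in general position with respect to each other. They are 3--dimensional, in a 5--manifold. Hence there are no triple points, and the curves of cusps and the finitely many points of types (c) and (d) miss the other local branch sets. As in any generic regular homotopy of surfaces \cite{FQ,HKM}, double points are transverse in each slice except at finitely many finger and Whitney moves. The two pieces involved come from disjoint pairs of sheets, so these are instances of move I or its inverse.

At a point of type (d), a small unknotted sphere appears or disappears, and it joins an otherwise unbranched sheet to the rest of the covering. This is a stabilization or its inverse. Points of type (c) give moves II and III. At all other times the branch surface is locally constant in smooth coordinates, so it changes by ambient isotopy.
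\end{proof}

\section{Constructing a family of coverings}\label{sec:family}

Throughout this section, $p_0$ and $p_1$ are coverings by diffeomorphic manifolds. After stabilizing, we assume that they have the same degree $d$.

\subsection{Morse 2--functions}

Let $D_\rho\subset\R^2$ be the disk of radius $\rho$, and write $S^4=(D_2\times\Ch)\cup(S^1\times B^3)$, where $\Ch$ is the Riemann sphere. Isotope the branch surfaces $F_0$ and $F_1$ into a small ball in $\Int D_{1/2}\times\C$. The complement of this ball is covered by $d$ disjoint balls under each $p_i$. By the disk theorem, we may identify $M_0$ with $M_1$ so that $p_0=p_1$ over this complement.

Isotope further so that near each cusp, $u$ is a coordinate on $D_2$ and $w$ is a complex coordinate on $\Ch$. Away from the cusps, arrange that $F_i\to D_2$ is a generic map of surfaces. On $X=p_i^{-1}(D_1\times\Ch)$ write $p_i=(G_i,\varphi_i)$.

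Recall that a \emph{Morse 2--function} is a generic map to a surface. On a 4--manifold it is \emph{indefinite} if all of its folds have the form $(x,\zeta,n)\mapsto(x,|\zeta|^2-n^2)$, with $\zeta\in\C$ and $x,n\in\R$.

\begin{lemma}\label{indefinite}
The map $G_i:X\to D_1$ is an indefinite Morse 2--function.
\end{lemma}

\begin{proof}
The critical points of $G_i$ are the ramification points lying over critical points of $F_i\to D_1$. Near one of them, $p_i$ is the identity along $F_i$ and is $z\mapsto z^2$ in the normal planes. The projection to $D_1$ is a submersion, so its component in the cokernel direction is nonzero on the normal plane. Thus the Hessian of $G_i$ in the variable $z$ is a nonzero real linear function of $z^2$, and has signature $(1,1)$. By the splitting lemma, $G_i$ is the fold or cusp of $F_i\to D_1$ plus this quadratic form.
\end{proof}

We use the following case of the uniqueness theorem of Gay and Kirby. It does not require the fibers to be connected.

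\begin{theorem}[{\cite[Theorem 1.2]{GK}}]
Let $Y$ be a compact, connected, oriented 4--manifold. Two indefinite Morse 2--functions $(Y,\partial Y)\to(D^2,\partial D^2)$ that agree on $\partial Y$ are joined, rel boundary, by a generic homotopy in which no definite folds occur.
\end{theorem}

Apply this over $D_{1/2}$. We obtain a homotopy $G_t:X\to D_1$, which we take to be constant over $D_1\setminus D_{1/2}$ and for $t$ near $0$ and $1$. Set
\[
W=X\times[0,1],\qquad B=D_1\times[0,1],\qquad G:W\to B,\quad G(\,\cdot\,,t)=(G_t,t).
\]
Let $N$ be the neighborhood of $\partial B$ on which $t$ is near $0$ or $1$ or the first coordinate lies outside $D_{1/2}$. The maps $\varphi_0$ and $\varphi_1$ define $\varphi:G^{-1}(N)\to\Ch$. Our goal is to extend $\varphi$ over $W$, at the cost of adding sheets. We will shrink $N$ slightly when necessary.

Let $Z$ be the critical set of $G$. The local models of a generic homotopy \cite{GK} show the following.
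\begin{itemize}
\item[$\circ$] The set $Z$ is a compact surface, and $G|_Z$ is finite-to-one.
\item[$\circ$] At $y\in Z$, the kernel $K_y$ of $dG$ is 3--dimensional, and the Hessian $q_y$ on $K_y$ takes both signs.
\item[$\circ$] The form $q_y$ has rank two along a compact 1--manifold $Z_c\subset Z$, which consists of cusps (including their births and deaths) and swallowtails.
\item[$\circ$] Each point of $Z\setminus Z_c$ has a \emph{fold chart}, in which $G(x,t,\zeta,n)=(x,t,r)$ with $r=|\zeta|^2-n^2$.
\end{itemize}
Off $Z$, the fibers of $G$ are oriented surfaces.

\subsection{Positive maps}

All maps on open subsets of $W\setminus Z$ will be smooth along the fibers, with derivatives along the fibers continuous on $W\setminus Z$. Let $J$ be a smooth family of complex structures on the fibers.

\begin{definition}
A map to $\Ch$ is \emph{$J$--positive} if its Jacobian along the fibers is positive except at its \emph{ramification points}, near which it is $J$--holomorphic and nonconstant on each fiber.
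\end{definition}

Call a cutoff function \emph{adapted} if it is locally constant along the fibers near the ramification points. Every point has adapted bump functions with arbitrarily small support. Indeed, near a ramification point we may multiply a bump function on $B$ by a bump function on the fiber that varies only on an unramified annulus. We will use the following observation repeatedly, with $1/\varphi$ in place of $\varphi$ near poles:
\begin{itemize}
\item[$(\ast)$] Let $\varphi$ be $J$--positive and let $\chi$ be adapted. Suppose that, near the support of $\chi$, a map $\varphi'$ is sufficiently $C^1$--close to $\varphi$ along the fibers and is $J$--holomorphic near the ramification points of $\varphi$. Then $\chi\varphi'+(1-\chi)\varphi$ is $J$--positive.
\end{itemize}
This holds because a positive Jacobian is an open condition, and near the ramification points we are taking a convex combination of holomorphic functions.

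We say that a map is \emph{simply ramified} along a local section of $G$ if its differential along the fibers vanishes there and its quadratic part has positive Jacobian away from the origin.

\begin{lemma}\label{straighten}
Let $\varphi$ be a smooth map on an open subset of $W\setminus Z$. Suppose that at each point where its Jacobian along the fibers is not positive, $\varphi$ is either holomorphic and nonconstant in a smooth family of fiber coordinates, or simply ramified along a smooth section. Then $\varphi$ can be made $J$--holomorphic near a given compact set, for some $J$, by a modification that preserves these hypotheses, the ramification points, and their images.
\end{lemma}

\begin{proof}
A quadratic map of the plane with positive Jacobian has the form $\alpha z^2+\beta\bar z^2$, with $|\alpha|>|\beta|$, for a unique oriented conformal structure. Choose $J$ near the ramification points inducing these structures and agreeing with the given ones near the non-simple points. Using a partition of unity on $B$, choose a $J$--holomorphic $\varphi'$ that has the same 1--jet and $z^2$--term as $\varphi$ at the simple ramification points and equals $\varphi$ near the others. Then $\varphi-\varphi'=\beta\bar z^2+O(|z|^3)$.

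Replace $\varphi$ by $\varphi'+\chi(\varphi-\varphi')$. Here $\chi$ takes values in $[0,1]$, vanishes near the ramification points in the compact set, equals $1$ outside a thin neighborhood of them, and has $|z|\,|d\chi|$ small along the fibers. Since $|\alpha|>|\beta|$, the Jacobian stays positive for $z\ne0$. Finally, redefine $J$ away from the ramification points by pulling back the complex structure of $\Ch$.
\end{proof}

\subsection{Extension over the critical set}\label{sec:critical}

Call a function near $Z$ \emph{basic} if it is locally a smooth function of $G$. Since $G|_Z$ is finite-to-one, a bump function on $B$ with small support pulls back to a basic bump function near any given point of $Z$. Hence there are basic partitions of unity near $Z$.

For $y\in Z$, let $\Lambda_y$ be the space of real linear maps $\lambda:K_y\to\C$ of rank one such that $q_y$ is nondegenerate and indefinite on $\ker\lambda$. This is an open condition on maps of rank one.

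\begin{definition}\label{plain}
A continuous function $\varphi$ is \emph{plain} at $y\in Z$ if near $y$ it can be written as $\varphi=u(s+i\eta)$, where $u$ is basic with $|u|=1$, and $s$ and $\eta$ are real functions satisfying the following.
\begin{enumerate}
\item The function $s$ is smooth and $u\,ds|_{K_y}\in\Lambda_y$. Thus $(G,s)$ is a fold map, of the form $(\xi,y_1,y_2)\mapsto(\xi,y_1^2-y_2^2)$ with $\xi\in\R^3$. Its critical set $R$ contains $Z$.
\item The restriction $\eta|_R$ is smooth, $ds\wedge d\eta>0$ on the fibers off $R$, and $\varphi$ is simply ramified along $R\setminus Z$.
\end{enumerate}
\end{definition}

The triple $(u,s,\eta)$ may be replaced by its negative, and we only require it to be globally defined up to this sign.

Near a plain point, $\eta$ is strictly monotone on each oriented branch of each hyperbola $y_1^2-y_2^2=\mathrm{const}$. So $(G,\varphi)$ is a double covering branched along the image of $R$. This image is smooth, because $(G,s)|_R$ is an immersion. The function $t$ has no critical points on $R$, because $dt$ is nonzero and vanishes on $\ker d(G,s)$, which is complementary to $TR$. The local branch set is therefore of type (a) in Definition~\ref{standard}.

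The map $\varphi$ on $G^{-1}(N)$ is plain at each point of $Z$. Indeed, by the proof of Lemma~\ref{indefinite}, $d\varphi|_{K_y}$ lies in $\Lambda_y$, and we may take any basic $u$ close to the direction of its image. Then $R$ is the ramification set.

\begin{proposition}\label{nearZ}
The map $\varphi$ extends over a neighborhood of $Z$ so that, at each point of $Z$, the local branch set of $(G,\varphi)$ is of type (a) or is the model for move III. There are moreover compact neighborhoods $N_1\subset\Int N_2$ of $Z$ and a family $J$ near $W\setminus\Int N_1$ such that, after a small modification, the following hold.
\begin{enumerate}
\item The map $\varphi$ is finite near $N_2$. It is $J$--holomorphic and nonconstant on the fibers near $(N_2\cup G^{-1}(N))\setminus\Int N_1$.
\item Every ramification point in $N_1\setminus Z$ is simple or belongs to a model for move III.
\end{enumerate}
The branch set near $\partial B$ is unchanged.
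\end{proposition}

\begin{proof}
\textbf{1. Choosing the derivative.} We first extend the section $\lambda=u\,ds|_K$ of $\Lambda$, which is given near $\partial Z$. For $y\in Z_c$, the space $\Lambda_y$ consists of the maps of rank one that are nonzero on the radical of $q_y$, and is connected. So $\lambda$ extends over the 1--manifold $Z_c$, and then over a neighborhood of it.

Over $Z\setminus Z_c$, the spaces $\Lambda_y$ form a bundle. In a fold chart, the fiber deformation retracts to the torus of maps
\[
(\zeta,n)\mapsto A\zeta+A'\bar\zeta,\qquad |A|=|A'|=1.
\]
Hence $\lambda$ extends over the complement of finitely many small disks in $Z\setminus Z_c$. By subdividing these disks, we may assume that around each one, one of $A,A'$ has winding number $\pm1$ and the other has winding number $0$. The symmetry $(\zeta,n)\mapsto(\bar\zeta,-n)$ exchanges $A$ and $A'$, and we may also reverse $x$. So we may assume that around each disk $A'=1$ and $A$ winds like $t+ix$, where $t$ is measured from the center of the disk.

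\textbf{2. Filling the disks.} In the fold chart at such a disk, put $\kappa=n/|\zeta|$ where $r>0$ and $\kappa=\operatorname{sign}n$ where $r\le0$, and set
\[
z=(1+\kappa)\zeta,\qquad v=(1-\kappa)\bar\zeta .
\]
Then $zv=r_+$, and these functions identify the chart with a neck. We choose the chart at the outset so that $z$ and $v$ preserve the orientation of the fibers. Extend $A$ over the disk so that it equals $t+ix$ near the center and has no other zero. Let $\beta(x,t)$ be a cutoff function equal to $1$ near the center and to $0$ near the boundary, and define
\[
\varphi=\beta z^2+Az+v .
\]
At the center this is the model for move III. At the other points of the disk, Lemma~\ref{necklemma} gives a local branch set of type (a). Near the boundary of the disk, write $A=u^2$. Then
\[
\varphi=2u\big(\operatorname{Re}(u\zeta)+i\kappa\operatorname{Im}(u\zeta)\big).
\]
This is plain, with $R=\{n=\operatorname{Im}(u\zeta)=0\}$ and $\lambda=A\zeta+\bar\zeta$. Condition (ii) of Definition~\ref{plain} holds because $\eta|_R=0$ and $\varphi=Az+v$ is holomorphic on the fibers, with simple critical points along $R\setminus Z$.

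\textbf{3. Extending over the rest of $Z$.} In this step we keep the existing choices near $\partial Z$ and near the disks. Choose a basic $\pm u$ approximating the direction of the image of $\lambda$. Near each point of $Z$, choose a real function whose differential on $K$ approximates $\operatorname{Re}(\lambda/u)$, and patch these by a basic partition of unity to obtain $s$. Basic functions have zero differential on $K$, so $ds|_K$ still approximates $\operatorname{Re}(\lambda/u)$. This gives condition (i).

For this $s$, condition (ii) is solved locally by $\eta=\pm2y_1y_2$. The condition is preserved by convex combinations with basic coefficients. A second basic partition of unity therefore produces $\eta$.

\textbf{4. Making $\varphi$ holomorphic.} Choose $N_1$ and $N_2$ inside a small neighborhood of $Z$. Off $Z$, the map $\varphi$ fails to be smooth only along $r=0$ in the charts of Step 2. Any ramification point there is simple, with $\varphi=c+z'^{\,2}$ for continuous families of values $c$ and fiber coordinates $z'$. Approximate $c$ and $z'$ by smooth families, and approximate $\varphi$ in the $C^1$ sense along the fibers elsewhere. This makes $\varphi$ smooth near $N_2\setminus\Int N_1$. Now apply Lemma~\ref{straighten}, and extend $J$ arbitrarily. Near the cusps of $F_i$ the map is already holomorphic, by our choice of coordinates.
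\end{proof}

\subsection{Extension with poles}\label{sec:poles}

We now choose smooth functions $r_j:B\to\R$ whose positive sets $U_j=\{r_j>0\}$ cover $B$, and fiberwise meromorphic functions $\psi_j$ defined over neighborhoods of $\overline{U_j}$. The first two take care of $\partial B$.

Choose $h:D_1\to\R$, with $0$ and $1$ as regular values, such that $h>1$ on $D_{3/4}$ and $\{0\le h\le1\}$ is a strip that cuts off a half-disk $\{h<0\}$. Let $r_0$ equal $h$ near $\partial B$, with $\overline{U_0}\subset\Int N$, and with the arc $\{r_0=0\}$ moving by an isotopy as $t$ varies. Thus the slices of $U_0$ shrink quickly to a thin neighborhood of an arc of $\partial D_1$, and grow back just before $t=1$. Put $\psi_0=\varphi$. Its poles are $d$ disjoint sections, and they are simple because $F_i$ misses $D_1\times\{\infty\}$.

Put $r_1=1-h$. Over $U_1$ the fiber consists of $d$ spheres, each with coordinate $z=\varphi$. On the $k$th sphere, set
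\[
\psi_1=3k+\frac1{z-3k}.
\]
The purpose of $\psi_1$ is to let the poles of $\varphi$ be cut off along an arc. Cutting them off along a circle would change the manifold.

Let $C$ be a compact neighborhood of $N_2\setminus\Int N_1$ near which $\varphi$ is finite and $J$--holomorphic.

\begin{lemma}\label{runge}
Given $\varepsilon>0$, there are round balls $U_2,\dots,U_m$, with closures in $\Int B$, that cover $B\setminus(U_0\cup U_1)$. There are also smooth families $\psi_j$ of meromorphic functions, defined on the fibers of a neighborhood of $C\cup(W\setminus\Int N_1)$ over a neighborhood of $\overline{U_j}$, with the following properties.
\begin{enumerate}
\item On $C$ we have $|\psi_j-\varphi|<\varepsilon$.
\item The poles outside $N_1$ are simple and form sections over $\overline{U_j}$. All such sections, for $j=0,\dots,m$, are pairwise disjoint.
\item The function $\psi_j$ has a pole on each component of each fiber that misses $N_2$.
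\end{enumerate}
\end{lemma}

\begin{proof}
We use two classical facts about a closed Riemann surface of genus $g$. First, a function holomorphic near a proper compact subset is a uniform limit there of meromorphic functions with poles off that subset (Runge's theorem; see \cite{FFW}). Second, for effective divisors $\Delta$ of degree at least $2g$, the spaces $H^0(\mathcal O(\Delta))$ form a smooth vector bundle as $\Delta$ and the complex structure vary, and a generic element has polar divisor exactly $\Delta$. This follows from Riemann--Roch and \cite{KS}.

Over a small ball $B'\subset B$, the set $C\cup(W\setminus\Int N_1)$ lies in the interior of a product $B'\times S\subset W\setminus Z$, with $S$ a compact surface. Cap off $S$ to a closed surface $\widehat S$ and extend $J$. Finitely many such balls $B'$ cover the compact set $B\setminus(U_0\cup U_1)$, and we treat them one at a time.

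Fix a point $b$ of this set in $B'$. The set $C$ contains no component of $\widehat S$, since $\varphi$ is finite, holomorphic and nonconstant near $C$. By the two facts, we can approximate $\varphi$ on the fiber of $C$ over $b$ by a meromorphic function on $\widehat S$ whose poles are simple, with at least $2g+2$ on each component of genus $g$. We may assume that they avoid $C$ and the finitely many poles over $b$ chosen at earlier stages. Extend this function to nearby fibers, keeping the poles at the same points of $\widehat S$. All of these conditions persist over a small closed ball about $b$.

Select finitely many of these small balls. Finally, move the poles slightly so that different functions belonging to $B'$ have poles at different points of $\widehat S$.
\end{proof}

Choose an adapted cutoff $\chi$ equal to $1$ near $N_1$ and to $0$ near $W\setminus\Int N_2$. Define
\begin{equation}\label{sum}
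\Phi=\chi\varphi+(1-\chi)\sum_j\rho_j\psi_j,\qquad \rho_j=\frac{(r_j)_+}{\sum_k(r_k)_+}.
\end{equation}
For small $\varepsilon$, observation $(\ast)$ shows that $\Phi$ is $J$--positive on $N_2\setminus\Int N_1$. Outside $N_2$ it is meromorphic on each fiber. It is nonconstant there, either because it is close to $\varphi$ on $C$ or by (ii) and (iii).

The map $\Phi$ is discontinuous where a pole is switched off, and we repair this by adding sheets. Near a pole section of $\psi_j$ outside $N_2$, use the fiber coordinate $z=1/\psi_j$. Then
\begin{equation}\label{bubble}
\Phi=g(b,z)+\frac{(r_j)_+\,e(b)}{z},
\end{equation}
with $g$ holomorphic in $z$, and with $g$ and $e\neq0$ continuous. This is a neck, with $v=(r_j)_+e/z$, in which we let $v$ range over all of $\Ch$. Over $U_j$ this does not change the fiber. Over the wall it attaches a sphere, mapped with degree one by $g(b,0)+v$, and beyond the wall this sphere is a separate component of the fiber. We continue it as a trivial sheet over $B\setminus U_j$. Doing this for every pole gives a space $E'$, and $(G,\Phi)$ becomes a continuous proper map $E'\to B\times\Ch$.

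\begin{lemma}\label{ends}
The map $E'\to B\times\Ch$ extends to a family of coverings of $S^4$, constant outside $D_1\times\Ch$. Its ends are obtained from $p_0$ and $p_1$ by $d$ stabilizations.
\end{lemma}

\begin{proof}
Near $\partial B$ only $\rho_0$ and $\rho_1$ are nonzero. Where $h\ge1$ we have $\Phi=\varphi$. Over the strip, on the $k$th sphere,
\[
\Phi=3k+h\,(z-3k)+\frac{1-h}{z-3k},
\]
which is a double covering branched along $(w-3k)^2=4h(1-h)$. Where $h<0$ there is no branching.

Extend $h(1-h)$ to a function $\omega$ on $D_2$ such that $\{\omega\ge0\}$ is a disk in $\Int D_2\setminus D_{3/4}$, with $0$ a regular value, and such that $\omega\le\frac14$. The surfaces $\{(w-3k)^2=4\omega,\ \omega\ge0\}$ are unknotted spheres, split from each other and from $F_i$. Label the $k$th one by $(k\ \,d{+}k)$. The result is a $d$--fold stabilization of $p_i$, and it agrees with $(G,\Phi)$ near $\partial B$, apart from the trivial sheets with $j\ge2$. Glue in its restriction to the complement of $D_1\times\Ch$, which is the same for $i=0,1$.

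Extend the sheets with $j\ge2$ trivially over the rest of $S^4$, and declare such a sheet spare when the slice of $\overline{U_j}$ is empty.
\end{proof}

\subsection{Conclusion: completeness of the moves}\label{sec:conclusion}

\begin{proposition}\label{generic}
The family of Lemma~\ref{ends} can be made 1--standard without changing its ends.
\end{proposition}

\begin{proof}
No change is needed near $\partial B$.

\textbf{1. The pinch points.} Consider a neck \eqref{bubble} at a point $b_0$ of its wall. The function $g(b_0,\cdot)$ is nonconstant, so for $b$ near $b_0$ some small annulus about $z=0$ contains no ramification points. As in $(\ast)$, we can realize any small change of $g$ and $e$ near the pinch point, cutting it off on this annulus. We first make $g$ and $e$ smooth near all pinch points. The wall is 2--dimensional, so we can then arrange that $a=\partial_zg(b,0)$ has finitely many zeros on it, all nondegenerate. We can also arrange that at each zero, $\partial_z^2g\ne0$ and $t$ is regular on the wall.

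Where $a\ne0$, Lemma~\ref{necklemma} applies. The local branch set has type (a) wherever $t$ is regular on the wall. The only other wall points are the bottom and top of a ball $U_j$ with $j\ge2$. At the bottom, $t$ has a nondegenerate minimum on the wall and increases with $r_j=\mu^2$. So $t$ has a nondegenerate minimum on the local branch set, and the sheet added for this pole was spare until then. This is type (d), and the top is similar.

Now let $b_0$ be a zero of $a$, and choose coordinates $(x,r_j,t)$ centered at $b_0$. Write
\[
g(b_0,z)=c_0+k_0z^2+O(z^3),\qquad e_0=e(b_0).
\]
Choose $\nu$ with $\nu^3=e_0/k_0$. After reversing $x$ if necessary, $a$ has the same local degree on the wall as $k_0\nu(t+ix)$. We may therefore make these two functions equal near $b_0$ without creating other zeros. On a small enough annulus the term $k_0z^2$ dominates the higher terms in the $C^1$ sense. So we can also remove those terms, and make the other coefficients constant, near the pinch point over $b_0$. Substituting $z=\nu z'$ gives
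\[
\frac{\Phi-c_0}{k_0\nu^2}=z'^{\,2}+(t+ix)z'+\frac{(r_j)_+}{z'} .
\]
This is the model for move III.

\textbf{2. The remaining points.} The local branch sets are now as required in small neighborhoods of $Z$ and of the pinch points, except for creases in simple pieces. On the rest of $W$, the map $\Phi$ is $J$--positive, or has only the ramification described in Proposition~\ref{nearZ}(ii). By $(\ast)$ we may smooth it outside $N_1$ and these neighborhoods, and then add arbitrary small cubic polynomials in local holomorphic fiber coordinates, with coefficients depending on $b$. Simple ramification and the nondegenerate cusps already present are stable under these changes.

Since $\dim W=5$, Sard's theorem lets us assume that $\partial_z\Phi$, $\partial_z^2\Phi$ and $\partial_z^3\Phi$ never vanish together. We may also assume that the first two vanish transversely along a curve, on which $t$ is Morse. Off this curve, each ramification point is simple and its local branch set is the graph of a function on $B$.

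Near the curve, Weierstrass preparation writes $\partial_z\Phi$ as a unit times $(z-z_0)^2-\delta$, where $z_0$ and $\delta$ are smooth functions of $b$. Transversality says that $\delta$ is a submersion at its zeros. The two critical values are $c\pm k\delta^{3/2}$, with $c$ and $k\neq0$ smooth. After an affine change of $w$, the local branch set is thus $\{w^2=\delta^3\}$.

Where $t$ is regular on the curve, $(\delta,t)$ are coordinates on $B$, and we have type (b). At an extremum of $t$, there are coordinates $(x,y,t)$ in which $\delta$ is obtained from $x^2\mp t+iy$ by applying a function with values in $GL_2^+(\R)$. Deforming this function to the identity near the point gives the model for move II or its inverse.

\textbf{3. Creases.} Any remaining crease lies in a simple piece that is a graph over $B$. Approximating its defining function by a smooth one gives type (a). Near a model for move III, this is the rounding of Definition~\ref{moves}.
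\end{proof}

\begin{theorem}\label{main}
Let $p_0:M_0\to S^4$ and $p_1:M_1\to S^4$ be coverings. Then $M_0$ and $M_1$ are diffeomorphic if and only if the labelled branch surfaces are related by a finite sequence of isotopies, stabilizations, moves I, II, III, and their inverses.
\end{theorem}

\begin{proof}
The moves preserve the manifold by Proposition~\ref{sound}. Conversely, suppose that $M_0\cong M_1$. Lemma~\ref{ends} and Proposition~\ref{generic} give a 1--standard family whose ends are obtained from $p_0$ and $p_1$ by isotopy and stabilization. Proposition~\ref{getmoves} turns this family into a sequence of moves.
\end{proof}

\section{Some sample applications}\label{sec:applications}

\subsection{A calculus for closed 4--manifolds}

Every closed, connected, oriented 4--manifold admits a covering \cite{P95,IP}, so Theorem~\ref{main} gives the following.

\begin{corollary}\label{calculus}
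Closed, connected, oriented 4--manifolds up to diffeomorphism correspond bijectively to labelled surfaces in $S^4$ up to isotopy, stabilization, and moves I, II, III.
\end{corollary}

In particular, an isotopy invariant of labelled surfaces is an invariant of the covering manifold exactly when it is unchanged by stabilization and the three moves. The identity of $S^4$ has empty branch surface. So a covering manifold is diffeomorphic to $S^4$ exactly when the moves can remove its branch surface entirely.

\subsection{Counting nodes and cusps}

The congruences in the next corollary can also be obtained from characteristic classes. We include them because they show what the moves detect.

\begin{corollary}
Every covering of $S^4$ has an even number of nodes, and its signed number of cusps is divisible by three. Neither move I nor move III can be omitted from Theorem~\ref{main}.
\end{corollary}

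\begin{proof}
Only move I changes the number of nodes, and it does so by two. Only move III changes the signed number of cusps, and it does so by three. By \cite{IP} and Theorem~\ref{main}, every labelled surface is related by moves to an embedded one, which gives the congruences.

For the last statement it suffices to find coverings to which the two moves apply. Move I applies to the union of three split unknotted spheres labelled $(1\,2)$, $(2\,3)$ and $(3\,4)$. Move III applies to the double of the ball in its own model.
\end{proof}

We do not know whether move II follows from the others, or whether two coverings of the same sufficiently large degree can always be related without changing the degree.

\end{document}
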